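\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath,mathrsfs}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bT}{\mathsf{T}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\cK}{\mathscr{K}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\hO}{\widehat{\mathscr{O}}}
\newcommand{\Ovir}{\mathscr{O}_{\mathrm{vir}}}
\newcommand{\Kvir}{\mathscr{K}_{\mathrm{vir}}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fu}{\mathfrak{u}}
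\newcommand{\DT}{\mathsf{DT}}
\newcommand{\PT}{\mathsf{PT}}
\newcommand{\vd}{\mathrm{vd}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}

\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}{Corollary}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}

\begin{document}

\title{Ideals, Pairs, and Membranes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{A short introduction}

\subsection{Overview}

Let $X$ be a smooth complex 3-fold with line bundles $\cL_1,\cL_2$ such that
$\cL_1\otimes\cL_2=\cK_X$. Nekrasov and Okounkov \cite{NO} define
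$K$-theoretic counts of curves in $X$, which should compute the index of
M-theory on the total space $Z$ of $\cL_1\oplus\cL_2$. This index is expected
to be a product of two factors, one coming from membranes and one from
supergravity. Accordingly, they conjecture in \cite[\S2.4]{NO} that the counts
of ideal sheaves, of stable pairs, and of points are related by
\begin{equation}\label{DTPT}
\sZ_{\DT,\beta}=\sZ_{\PT,\beta}\cdot \sZ_{\DT,0}\,.
\end{equation}
The last factor is given by Nekrasov's formula, proved in \cite{Ok}.
Conjecture~1 of \cite{NO}, which we call the \emph{membrane conjecture},
describes $\sZ_{\PT}$ as the symmetric algebra on the index of a moduli space
of membranes in $Z$.

Our main result is a proof of \eqref{DTPT} for every smooth quasiprojective
3-fold, with no toric, Calabi-Yau, or positivity assumption. We show that the
factorization takes place before any alternating sum is formed. It holds
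separately in each cohomological degree, as an equality of classes of coherent
sheaves on a space of curves and points. This is Theorem~\ref{t1}.

The same method tests the membrane conjecture. If $\cL_1$ and $\cL_2$ are
negative, no curve can leave $X$, and $\sZ_{\PT,\beta}$ should be a Laurent
polynomial in the boxcounting variable $q$. Theorem~\ref{t2} proves this in
all degrees, together with the symmetry $q\mapsto q^{-1}$, by a vanishing
theorem for the cohomology groups.

On the other hand, the membrane conjecture is false for the stable membranes
tentatively proposed in \cite[\S4]{NO}. Theorem~\ref{t3} shows that on a local
elliptic curve no other stability condition on maps can repair it. We do not
construct the correct moduli of membranes, and we do not prove that
$\sZ_{\PT,\beta}$ is rational for general $X$.

\subsection{Earlier work}

\subsubsection{}
For numerical invariants of projective Calabi-Yau 3-folds, the DT/PT
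correspondence of \cite{PT} was proved by Bridgeland \cite{Br} and Toda
\cite{To1}. For topological Euler characteristics of moduli spaces on
arbitrary 3-folds it is due to Stoppa and Thomas \cite{ST}. We take from these
papers the idea of stratifying one stack in two ways. The use of derived
duality in Theorem~\ref{t2} goes back to \cite{PT3,To2}.

Kuhn, Liu, and Thimm \cite{KLT} proved \eqref{DTPT} for toric $X$. Their
argument needs a symmetric obstruction theory and a torus which scales the
3-form. Rationality of cohomological stable pairs series for Fano 3-folds was
obtained by wall-crossing in \cite{AJ,KM}.

\subsubsection{}
The difficulty for general $X$ is the group $\Ext^3$. It is nonzero for every
nonzero $0$-dimensional sheaf, so the stack on the DT/PT wall has no virtual
structure sheaf. We use its dualizing complex instead. This complex has
cohomology in infinitely many degrees, and the terms of the wall-crossing
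formula have no Euler characteristics. They do have Poincar\'e series. We
prove that all connecting homomorphisms vanish, so that these series add up
and the infinite factors can be cancelled.

The computation of local cohomology by weights follows Teleman \cite{Te} and
Halpern-Leistner \cite{HL}. The vanishing of connecting maps is modeled on the
Atiyah-Bott lemma \cite{AB}, with cohomology operators in the sense of
Gulliksen \cite{Gu} in place of equivariant parameters.

\subsection{Plan of the paper}

Theorems \ref{t1} and \ref{t2} are stated in Section~\ref{s_res}.
Section~\ref{s_loc} computes the contribution of one stratum. This is applied
to curves in Section~\ref{s_fin} and to points in Section~\ref{s_wall}.
Section~\ref{s_ex} contains the counterexample. The vanishing of connecting
maps is proved in the Appendix.

\section{The results}\label{s_res}

\subsection{The integrand}

\subsubsection{}
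Let a torus $\bT$, possibly trivial, act on $X$, $\cL_1$, $\cL_2$, preserving
the isomorphism $\cL_1\otimes\cL_2=\cK$, where $\cK=\cK_X$. We write $K_\bT$
for the Grothendieck group of equivariant coherent sheaves.

If $X$ is not projective, we choose a smooth equivariant projective
compactification, extend $\cL_1$ to it, and extend $\cL_2$ as
$\cK\otimes\cL_1^{-1}$. Curve classes and moduli stacks are then taken on the
compactification, with the open condition that all supports lie in $X$.

\subsubsection{}
Let $\fP$ be the derived stack of rank one perfect complexes $I$ with
trivialized determinant and no negative self-extensions. Its tangent complex
is $\RHom(I,I)_0[1]$, see \cite{STV}. It contains the moduli spaces
$\DT_{\beta,n}$ of ideal sheaves and $\PT_{\beta,n}$ of stable pairs as open
substacks. Here $\beta$ and $n$ are the curve class and the Euler
characteristic of $\cO-I$. These two spaces are quasi-smooth, of virtual
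dimension
$$
\vd=-(\cK,\beta)\,.
$$
On $\fP$ we have line bundles
$$
\Kvir=\det\RHom(I,I)_0\,,\qquad
\bL_{\cL}=\det R\Gamma\big((\cO-I)\otimes\cL\big)\,,
$$
the second being additive in $\cL$. The series of \cite{NO} is
\begin{equation}\label{defZ}
\sZ_{\DT,\beta}=\sum_n(-1)^{(\cL_1,\beta)+n}\,q^{\,n-\vd/2}\,
\chi\Big(\DT_{\beta,n},\Ovir\otimes(\Kvir\otimes\bL_{\cL_1-\cL_2})^{1/2}\Big),
\end{equation}
and likewise for $\PT$. It is defined by localization whenever the $\bT$-fixed
loci are proper.

\subsubsection{}\label{s_root}
Let $\omega$ denote the dualizing complex of a derived stack. On a stack of
finite type it is bounded below and has coherent cohomology sheaves. Our basic
object is
$$
\hO=\omega\otimes\bL_{\cL_1}\,.
$$
On $\DT$ and $\PT$ we have $\omega=\Kvir[\vd]$, and $\Ovir$ is the class of
the derived structure sheaf \cite{CK}. Therefore the integrand in \eqref{defZ}
equals
\begin{equation}\label{compare}
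(-1)^{\vd}\,[\hO]\otimes\cP^{-1/2}\,,\qquad
\cP=\Kvir\otimes\bL_{\cL_1+\cL_2}\,.
\end{equation}
On a component of a fixed locus, the class of $\cP$ is a character times a
unipotent element. Hence $\cP^m$ makes sense in localized $K$-theory for
$m\in\frac12\Z$, after passing to a cover of $\bT$. Any square root of $\cP$
that exists as a line bundle has this class.

\subsection{Ideals and pairs}

\subsubsection{}
Let $\fM_{\beta,n}\subset\fP$ consist of the complexes
\begin{equation}\label{pair}
I=[\,\cO\xrightarrow{\ s\ }F\,]\,,\qquad \dim F\le 1\,,\quad
\dim\operatorname{Coker}s\le 0\,,
\end{equation}
with $\cO$ in degree $0$. It contains $\DT_{\beta,n}$ and $\PT_{\beta,n}$. We
will see that it has a good moduli space
$$
p:\fM_{\beta,n}\to M_{\beta,n}\,,
$$
whose points are Cohen-Macaulay curves together with an effective $0$-cycle.
Addition of $0$-cycles gives finite maps
$M_{\beta,n-k}\times M_{0,k}\to M_{\beta,n}$. We write $*$ for the exterior
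product followed by push-forward along these maps.

For an open substack $\fU\subset\fM_{\beta,n}$ we define the Poincar\'e series
$$
\sP(\fU)=\sum_i\tau^i\,\big[R^ip_*(\hO|_\fU)\big]\ \in\
K_\bT(M_{\beta,n})((\tau))\,.
$$
It makes sense for $\fM$, $\DT$, and $\PT$, where the direct images are
coherent. For $\DT$ and $\PT$ it is a Laurent polynomial.

\subsubsection{}
The main result of the paper is the following

\begin{Theorem}\label{t1}
For every smooth quasiprojective 3-fold $X$ and all $\beta$ and $n$,
$$
\sP(\DT_{\beta,n})=\sum_{k\ge0}\sP(\PT_{\beta,n-k})*\sP(\DT_{0,k})\,.
$$
\end{Theorem}

\begin{Corollary}\label{c1}
Formula \eqref{DTPT} holds whenever the $\bT$-fixed loci of the moduli spaces
are proper. In particular, it holds for every smooth projective 3-fold.
\end{Corollary}

\subsection{Membranes that cannot leave $X$}

Suppose $\cL_1$ and $\cL_2$ have negative degree on every complete curve in
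$X$. Then every complete curve in $Z$ lies in $X$. Examples include
$\cO(-1)\oplus\cO(-3)$ over $\mathbb P^3$, $\cO(-1)^{\oplus2}$ over a cubic
3-fold, and local curves of any genus with $\deg\cL_i<0$.

\begin{Theorem}\label{t2}
Under this assumption there are $\bT$-equivariant isomorphisms
$$
H^i\big(\PT_{\beta,n},\,\omega\otimes\bL_{\cL_1}\otimes\cP^m\big)\cong
H^i\big(\PT_{\beta,\vd-n},\,\omega\otimes\bL_{\cL_2}\otimes\cP^m\big)
$$
for all $i,m\in\Z$. In particular, all these groups vanish for $n\gg0$.
\end{Theorem}

\begin{Corollary}\label{c2}
If in addition $X$ is projective, then $\sZ_{\PT,\beta}$ is a Laurent
polynomial in $q^{1/2}$. It is invariant under
$(q,\cL_1,\cL_2)\mapsto(q^{-1},\cL_2,\cL_1)$.
\end{Corollary}

\section{The contribution of a stratum}\label{s_loc}

\subsection{Stacks of triangles}

\subsubsection{}
Let $\fZ$ be the product of an open substack of $\fP$, with points $I'$, and
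an open substack of the derived stack of sheaves $Q$ of dimension $\le1$ with
fixed Chern character. On $\fZ$ we have perfect complexes
$$
E=\RHom(I',Q)\,,\qquad E_\cK=\RHom(I',Q\otimes\cK)\,,
$$
of ranks $\chi(Q)$ and $\chi(Q\otimes\cK)$. Scalar automorphisms of $Q$ grade
every complex on $\fZ$ by \emph{weight}. Both $E$ and $E_\cK$ have weight $1$,
and $\omega_\fZ$ has weight $0$. Only the weight $0$ part of a complex has
cohomology.

\subsubsection{}
Let $\fS^\pm$ be the stacks of exact triangles
$$
\fS^+:\ I'\to I\to Q[-1]\,,\qquad\qquad \fS^-:\ Q[-1]\to I\to I'\,,
$$
with their maps $\fZ\xleftarrow{\ \pi\ }\fS^\pm\xrightarrow{\ i\ }\fP$.
The line bundle $\det Q$ is canonically trivial on the classical truncation of
$\fZ\times X$, but possibly not on the derived stack. To keep $\det I$ trivial
we replace $I'$ by $I'\otimes\det Q$, and omit this from the notation.

The stack $\fS^\pm$ is the total space of a complex $T^\pm$ on $\fZ$, and the
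normal complex of $i$ is pulled back from a complex $N^\pm$ on $\fZ$. By Serre
duality,
\begin{equation}\label{TN}
T^-=N^+=E\,,\qquad T^+=N^-=\RHom(Q,I')[2]=E_\cK^\vee[-1]\,.
\end{equation}
We call $\fS^\pm$ a \emph{stratum} in an open substack $\fU\subset\fP$ if
\begin{enumerate}
\item[(1)] $i$ is a closed embedding into $\fU$;
\item[(2)] the fibers of $T^\pm$ have no cohomology in degrees $>1$.
\end{enumerate}
The second condition says that $\pi$ is quasi-smooth. We do not ask $\fZ$,
$\fU$, or $i$ to be quasi-smooth.

\subsection{Local cohomology}

\subsubsection{}
The line bundles $\bL_{\cL_1}$ and $\cP$ on $\fS^\pm$ are pulled back from
$\fZ$. Put
$$
\cD^\pm=\bL_{\cL_1}\otimes(\det T^\pm)^{-1}\,.
$$
Since $\bL_{\cL_1}$ has weight $\chi(Q\otimes\cL_1)$ and
$\det T^+=\det E_\cK$, we find
\begin{equation}\label{wt}
\operatorname{weight}\cD^+=-(\cL_2,[Q])\,,\qquad
\operatorname{weight}\cD^-=(\cL_1,[Q])\,.
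\end{equation}
The weight of $\Kvir$ is $-\chi(Q)-\chi(Q\otimes\cK)$, so $\cP$ has weight $0$.

\subsubsection{}
We write $\Gamma_\fS$ for the complex of sheaves of local cohomology along
$\fS$.

\begin{Proposition}\label{p_loc}
Let $\fS=\fS^\pm$ be a stratum in $\fU$.
\begin{enumerate}
\item[(a)] If the sign is $+$ and $(\cL_2,[Q])<0$, then
$R\Gamma\big(\fU,\Gamma_\fS\hO\otimes\cP^m\big)=0$ for all $m\in\Z$.
\item[(b)] If $Q$ has finite length $k$, there is a canonical isomorphism
$$
R\Gamma(\fU,\Gamma_\fS\hO)\cong R\Gamma(\fZ,\omega_\fZ\otimes\cD^\pm)[\mp k]\,,
$$
compatible with \'etale localization on $\fZ$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Both statements are local on $\fZ$, so we may assume $\fZ$ is quasicompact.
Then cohomology commutes with filtered colimits.

For a closed embedding $i:\fS\to\fU$ of derived stacks with normal complex
$N$, the complex $\Gamma_\fS\,\omega_\fU$ has an exhaustive increasing
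filtration with quotients $i_*(\omega_\fS\otimes\Sym^jN)$, $j\ge0$. This is
the filtration by infinitesimal neighborhoods of \cite[Ch.~9, \S5]{GR}.

Since $\pi$ is quasi-smooth,
$\omega_\fS=\pi^*\big(\omega_\fZ\otimes(\det T^\pm)^{-1}\big)[\rk T^\pm]$.
Pushing the $j$th quotient for $\hO$ forward to $\fZ$, we get
$$
\omega_\fZ\otimes\cD^\pm\otimes\Sym^jN^\pm\otimes
\bigoplus_{l\ge0}\Sym^l(T^\pm)^\vee\,[\rk T^\pm]\,.
$$
By \eqref{TN}, both $N^\pm$ and $(T^\pm)^\vee$ have weight $\pm1$. Now use
\eqref{wt}. In case (a) all weights are positive. In case (b) only the term
$j=l=0$ has weight $0$, and $\rk T^\pm=\mp k$.
\end{proof}

\section{Finiteness}\label{s_fin}

\subsection{A self-dual stack}

Let $\fN_{\beta,n}\subset\fP$ be the open substack of complexes which have
Tor-amplitude $[-1,1]$ and are line bundles in degree $0$ outside a complete
subscheme of $X$ of dimension $\le1$. It need not be of finite type.

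Locally such a complex is $E^{-1}\to E^0\to E^1$. The first map is injective.
Its cokernel has projective dimension $\le1$ and is locally free in
codimension $1$, so it is torsion-free. Thus $\mathcal H^0(I)$ is an ideal
sheaf and $\mathcal H^1(I)$ has dimension $\le1$.

The stable pairs are exactly the points of $\fN$ at which $\mathcal H^1(I)$
has finite length. Indeed, in that case $\mathcal H^0(I)\to\cO$ extends to
$I$, because $\Ext^2(\mathcal H^1(I),\cO)=0$. The cone $F$ is a sheaf, and the
amplitude condition says that $\mathcal Ext^3(F,\cO)=0$, that is, $F$ is pure.

Derived duality $I\mapsto I^\vee$ is an isomorphism
\begin{equation}\label{dual}
\fN_{\beta,n}\cong\fN_{\beta,\vd-n}\,.
\end{equation}
It preserves $\omega$ and $\Kvir$. It exchanges $\bL_{\cL_1}$ and
$\bL_{\cL_2}$, since
$R\Gamma(I^\vee\otimes\cL_1)=R\Gamma(I\otimes\cL_2)^\vee[-3]$. Hence it
preserves $\cP$.

\subsection{Removing the unstable locus}

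\subsubsection{}
We have the following

\begin{Proposition}\label{p_one}
If $\cL_2$ has negative degree on every complete curve in $X$, restriction
gives an isomorphism
$$
R\Gamma(\fN_{\beta,n},\hO\otimes\cP^m)\cong
R\Gamma(\PT_{\beta,n},\hO\otimes\cP^m)\,.
$$
\end{Proposition}

\begin{proof}
Let $Q(I)$ be the quotient of $\mathcal H^1(I)$ by its largest subsheaf of
finite length. Fix a polarization and define
$$
\fU_{e,c}=\big\{\deg Q(I)<e\big\}\cup\big\{\deg Q(I)=e,\ \chi(Q(I))\ge c\big\}\,.
$$
The top cohomology sheaf $\mathcal H^1(I)$ commutes with base change, so
$\fU_{e,c}$ is open by properness of Quot schemes.

For $e>0$, form $\fS^+$ with $I'$ a stable pair and $Q$ any pure sheaf of
degree $e$ and Euler characteristic $c$. The classical truncation of $\fS^+$
is the relative Quot scheme of $\mathcal H^1(I)$ over $\fU_{e,c}$ with these
invariants. Its fibers are empty over $\fU_{e,c+1}$. Elsewhere they consist of
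the single quotient $Q(I)$, and the tangent space there is zero, because the
kernel has finite length and $Q(I)$ is pure. So $i$ is a closed embedding with
complement $\fU_{e,c+1}$.

Condition (2) requires $\Ext^{<0}(I',Q\otimes\cK)=0$. The only group in
question is $\Hom(\mathcal H^1(I'),Q\otimes\cK)$, which vanishes by purity.
Thus Proposition~\ref{p_loc}(a) applies, and $\fU_{e,c}$ and $\fU_{e,c+1}$
have the same cohomology.

For fixed $e$, the strata are empty when $c\gg0$, since the Euler
characteristic of a stable pair of given degree is bounded below. The
cohomology of an increasing union of open substacks is the limit of their
cohomologies. Hence $\{\deg Q\le e\}$ and $\{\deg Q\le e-1\}$ have the same
cohomology. As $e\le\deg\beta$, this proves the claim.
\end{proof}

\subsubsection{Proof of Theorem \ref{t2} and Corollary \ref{c2}}

Apply Proposition~\ref{p_one} to the left side of \eqref{dual}, and apply it
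with $\cL_1$ and $\cL_2$ exchanged to the right side. This gives the
isomorphism. The vanishing follows because $\PT_{\beta,\vd-n}$ is empty for
$n\gg0$.

If $X$ is projective, localization shows that $\chi(\PT,\hO\otimes\cP^m)$ is a
finite sum $\sum_w w^mf_w(m)$, with characters $w$ and polynomials $f_w$. Such
a sum is determined by its values at integers. So the resulting equality of
Euler characteristics also holds at $m=-\frac12$. The corollary now follows
from \eqref{defZ} and \eqref{compare}, since
$(\cL_2,\beta)+\vd-n\equiv(\cL_1,\beta)+n$ modulo $2$. \qed

\section{The DT/PT wall}\label{s_wall}

In this section we may assume $X$ is projective. The condition that supports
lie in a given open set defines an open subspace of $M_{\beta,n}$, compatibly
with addition of $0$-cycles, so the general case follows by restriction.

\subsection{The stack and its moduli space}

\subsubsection{}
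The following facts are standard in the Calabi-Yau and toric cases. We include
the argument for completeness.

\begin{Lemma}
The substack $\fM_{\beta,n}\subset\fP$ is open and of finite type, and its
classical truncation is the stack of pairs \eqref{pair}. It has a proper good
moduli space. Its closed points are the complexes
\begin{equation}\label{closed}
I_C\oplus\bigoplus_jV_j\otimes\cO_{x_j}[-1]\,,
\end{equation}
where $C$ is a Cohen-Macaulay curve, possibly empty, and the $x_j$ are
distinct points.
\end{Lemma}

\begin{proof}
We follow \cite[Theorem 2.7]{PT}. Let $I_A$ be a deformation of \eqref{pair}
over an Artinian ring, with trivialized determinant. Away from the support of
$F$, the trivialization is a map $I_A\to\cO$. We claim it extends uniquely to
$X$. By induction on the length of $A$, the obstruction is a section of
$\mathcal Ext^1(I,\cO)=\mathcal Ext^2(F,\cO)$, a sheaf with no subsheaves of
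finite length. Away from $\operatorname{Coker}s$ the complex $I_A$ is an ideal
sheaf, so the obstruction vanishes there, and hence everywhere. The cone of
$I_A\to\cO$ is a flat deformation of $F$. Thus the map from pairs to complexes
is an \'etale monomorphism on classical truncations. Boundedness follows from
that of Hilbert schemes, as $F$ is an extension of a sheaf of bounded length
by the structure sheaf of a subscheme.

By \cite[Theorem A]{AHH}, a stack of finite type over $\C$ with affine
diagonal has a separated good moduli space if it is $\Theta$-reductive and
$S$-complete. Each condition asks us to extend an equivariant family over the
origin of a regular surface with a $\C^\times$-action. The sheaf $F$ extends
uniquely \cite[\S7]{AHH}, and $s$ extends by Hartogs' theorem.

The central fiber $\bigoplus F_w$ is the associated graded of a filtration of
a pair \eqref{pair}, with $s$ in filtration degree $\ge0$. Therefore $s$
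generates $F_0$ generically, and $F_w$ has finite length for $w<0$. It also
has finite length for $w>0$. For $S$-completeness this follows from the
opposite filtration, and for $\Theta$-reductivity from the generic fiber. So
the central fiber lies in $\fM$. The good moduli space extends to the derived
stack by \cite{AHPS}, and we write $M$ for its classical truncation.

Every pair degenerates to one of the form \eqref{closed}, and a filtration of
\eqref{closed} has the same associated graded. This describes the closed
points. Finally, $\DT_{\beta,n}\to M_{\beta,n}$ is surjective, so
$M_{\beta,n}$ is proper.
\end{proof}

\subsubsection{}\label{s_norm}
Let $\fC_k$ be the derived stack of sheaves of length $k$. Its classical good
moduli space is $M_{0,k}$. For a family $Q$ of such sheaves over a classical
base, set $\Nm(\cL)=\det R\Gamma(Q\otimes\cL)/\det R\Gamma(Q)$. For any family
$P$ of perfect complexes,
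\begin{equation}\label{norm}
\det R\Gamma(Q\otimes P)=\big(\det R\Gamma(Q)\big)^{\rk P}\otimes\Nm(\det P)\,.
\end{equation}
Indeed, locally on the base a vector bundle is trivial near the support of
$Q$. The transition functions on the two sides then agree, by the formula for
the determinant of a matrix with commuting blocks. If $\cL$ comes from $X$,
then $\Nm(\cL)$ descends to $M_{0,k}$.

Under the direct sum map $\fM_{\beta,n-k}\times\fC_k\to\fM_{\beta,n}$, formula
\eqref{norm} shows that $\Kvir$ acquires the factor
$\det R\Gamma(Q)^{-2}\otimes\Nm(\cK)^{-1}$ on the classical truncation. The
bundle $\bL_{\cL_1+\cL_2}$ acquires the inverse factor. So $\cP$ pulls back to
$\cP\boxtimes\cO$. In particular, the stabilizers of the points \eqref{closed}
act trivially on $\cP$, and $\cP$ descends to $M_{\beta,n}$ by
\cite[Theorem 10.3]{Al}, compatibly with addition of $0$-cycles.

\subsection{Two stratifications}

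\subsubsection{}
For $I\in\fM_{\beta,n}$ let
$$
\ell^+(I)=\operatorname{length}\mathcal H^1(I)\,,\qquad
\ell^-(I)=\operatorname{length}\mathcal H^2(I^\vee)\,.
$$
These are the lengths of $\operatorname{Coker}s$ and of the largest subsheaf
of finite length in $F$. Both functions are upper semicontinuous, and
$$
\DT=\{\ell^+=0\}\,,\qquad\PT=\{\ell^-=0\}\,.
$$
Let $\fS_k^\pm$ be the stacks of triangles over
$$
\fZ_k^+=\DT_{\beta,n-k}\times\fC_k\,,\qquad
\fZ_k^-=\PT_{\beta,n-k}\times\fC_k\,.
$$
We claim $\fS^\pm_k$ is a stratum in $\{\ell^\pm\le k\}$, with complement
$\{\ell^\pm<k\}$.

The sheaves $\mathcal H^1(I)$ and $\mathcal H^2(I^\vee)$ are top cohomology
sheaves. The classical truncation of $\fS_k^\pm$ is the relative Quot scheme
of their quotients of length $k$, which gives condition (1). For (2) we use
\eqref{TN}. If $I'$ is an ideal sheaf, then $E_\cK$ lives in degrees $\ge0$.
If $I'$ is a stable pair, it has Tor-amplitude $[-1,1]$, so $E$ lives in
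degrees $\le1$.

\subsubsection{}\label{s_pieces}
We apply Proposition~\ref{p_loc}(b) over \'etale open sets of $M_{\beta,n}$.
The isomorphism is linear over functions on $M_{\beta,n}$, because the weight
$0$ functions on $\fS$ are the functions on $\fZ$.

The ratio of $\cD^\pm$ and the bundle $\bL_{\cL_1}$ of the first factor is
defined on all of $\fM_{\beta,n-k}\times\fC_k$. By \eqref{norm}, its classical
truncation is
$$
\Nm^+=\Nm(\cL_2^{-1})\,,\qquad \Nm^-=\Nm(\cL_1)\,.
$$
Push-forward to a good moduli space is exact. Hence local trivializations of
$\Nm^\pm$ on $M_{\beta,n-k}\times M_{0,k}$ lift to trivializations of this
ratio on the derived stack. Twisting by the ratio therefore tensors each
higher direct image with $\Nm^\pm$.

Put
$$
\sA^\pm_k=\tau^{\pm k}\sum_i\tau^i\,\big[R^ip_*\omega_{\fC_k}\otimes\Nm^\pm\big]
\ \in\ K_\bT(M_{0,k})((\tau))\,.
$$
By the K\"unneth formula and finiteness of the addition map, the local
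cohomology along $\fS_k^+$ and $\fS_k^-$ has Poincar\'e series
\begin{equation}\label{pieces}
\sP(\DT_{\beta,n-k})*\sA_k^+\qquad\textup{and}\qquad
\sP(\PT_{\beta,n-k})*\sA_k^-\,,
\end{equation}
respectively.

\subsubsection{The splitting lemma}

The series $\sA^\pm_k$ are infinite for $k>0$, and we cannot set $\tau=-1$ in
them. The following result makes this unnecessary. Its proof is in the
Appendix.

\begin{Lemma}\label{l_split}
For both signs and all $k>0$, the connecting homomorphisms
$$
R^ip_*\big(\hO|_{\{\ell^\pm<k\}}\big)\longrightarrow
R^{i+1}p_*\,\Gamma_{\fS_k^\pm}\big(\hO|_{\{\ell^\pm\le k\}}\big)
$$
are zero.
\end{Lemma}

\subsubsection{Proof of Theorem \ref{t1} and Corollary \ref{c1}}

By Lemma~\ref{l_split}, $\sP(\fM_{\beta,n})$ is the sum over $k$ of either
expression in \eqref{pieces}. Form generating series
$\sA^\pm=\sum q^k\sA_k^\pm$, $\sP_{\DT,\beta}=\sum q^n\sP(\DT_{\beta,n})$, and
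$\sP_{\PT,\beta}=\sum q^n\sP(\PT_{\beta,n})$. Then
$$
\sP_{\DT,\beta}*\sA^+=\sP_{\PT,\beta}*\sA^-\,.
$$
For $\beta=0$ this reads $\sP_{\DT,0}*\sA^+=\sA^-$. The series with $\beta=0$
form a commutative ring under $*$, and those of class $\beta$ form a module
over it. Since $\sA^+=1+O(q)$ is invertible, we conclude
$$
\sP_{\DT,\beta}=\sP_{\PT,\beta}*\sP_{\DT,0}\,.
$$
This is Theorem~\ref{t1}.

Each coefficient of this identity is a Laurent polynomial in $\tau$, so we may
set $\tau=-1$. We then localize on $M_{\beta,n}$ and multiply by $\cP^{-1/2}$,
which is compatible with $*$ by Section~\ref{s_norm}. The fixed locus
$M^\bT_{\beta,n}$ is the image of $\DT^\bT_{\beta,n}$, so it is proper under
the hypothesis of the corollary. Taking Euler characteristics and using
\eqref{compare} gives \eqref{DTPT}. \qed

\section{An example}\label{s_ex}

\subsection{A local elliptic curve}

\subsubsection{}
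Let $B$ be an elliptic curve and let $\cL_1,\cL_3\in\Pic^0B$ be linearly
independent over $\Z$. Set $\cL_2=\cL_1^{-1}$ and $\cL_4=\cL_3^{-1}$. Let $Z$
be the total space of $\bigoplus_{i=1}^4\cL_i$, and let $X$ be that of
$\cL_3\oplus\cL_4$. The only complete reduced curve in $Z$ is $B$.

The spaces $\PT(X)$ are proper of virtual dimension $0$. By virtual
Riemann-Roch \cite{FG}, the Euler characteristics in \eqref{defZ} are the
degrees of their virtual classes. These are well known, compare \cite{OP}:
$$
\sum_d z^d\,\sZ_{\PT,d[B]}=\prod_{d\ge1}(1-z^d)^{-1}=1+z+2z^2+\cdots\,.
$$
To recall the reason, localize along the fibers and deform $X$ to
$B\times\C^2$. For $n\ne0$, translations of $B$ act with finite stabilizers
and the invariant vanishes. For $n=0$ the moduli space is $\Hilb(\C^2,d)$, and
each fixed point contributes $1$.

The membrane conjecture thus requires index $1$ in class $[B]$. The symmetric
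square of this contributes $1$ to the coefficient of $z^2$. So it also
requires index $1$ for connected membranes of class $2[B]$.

\subsubsection{}
Let $\fH$ be the stack of finite maps $f:C\to Z$ of class $2[B]$ with finite
automorphism groups, where $C$ is a connected Cohen-Macaulay curve. Such a
curve is a double cover of $B$, possibly nonreduced. It is therefore a local
complete intersection, and $\fH$ has the perfect obstruction theory
$H^*(C,N_f)$. No choice of a subsheaf of $N_f$, as in \cite[\S4.2]{NO}, is
involved.

A stability condition should select an open and proper substack
$\mathsf{M2}\subset\fH$.

\begin{Theorem}\label{t3}
Suppose $\mathsf{M2}$ and a square root of $\Kvir$ on it are chosen compatibly
with isomorphisms and deformations of $Z$. Then
$$
\chi\big(\mathsf{M2},\Ovir\otimes\Kvir^{1/2}\big)\in\{0,3,4,7\}\,,
$$
so the membrane conjecture fails for $\mathsf{M2}$. For the stability
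condition of \cite[\S4.1.3]{NO}, $\mathsf{M2}$ is empty.
\end{Theorem}

\subsection{Double covers}

\subsubsection{}
We have $\cO_C=\cO_B\oplus J^{-1}$ for a line bundle $J$ of some degree $m$.
The algebra structure and the map to $Z$ are given by
$$
b\in H^0(J^2)\,,\qquad s\in\bigoplus_iH^0(\cL_i\otimes J^{-1})\,.
$$
Automorphisms of $J$ act on $b$ and $s$ with weights $2$ and $-1$, and the
stabilizer is finite when $(b,s)\ne0$. The obstructions are the groups $H^1$
of the same bundles.

The stability condition of \cite{NO} asks that $f$ be generically an
embedding, so that $b=0$, and that $m>0$. Then $s=0$ as well, so there are no
stable maps.

\subsubsection{}
For $m=0$, the stack $\fH$ consists of seven isolated unobstructed points.
Four of them are the double curves with $J=\cL_i$, and each has index $1$. The
other three are the connected \'etale double covers. Each of these has
stabilizer $\Z/2$, and index $0$ or $1$ depending on the square root.

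Moving $(B,\cL_1,\cL_3)$ through general values permutes the first four points
transitively, and also the last three. So their total contribution is $0$,
$3$, $4$, or $7$. All seven curves have the same degree and genus, so a sign
depending on these invariants would not help.

\subsubsection{}
For each $m\ne0$ there is one connected component. It is a weighted projective
bundle over $\Pic^mB$, associated with a vector bundle $\mathcal A$, and its
obstruction bundle is a twist of a vector bundle $\mathcal B$:
$$
\begin{array}{c|c|c}
 &\mathcal A&\mathcal B\\ \hline
m>0&H^0(J^2)&\bigoplus H^1(\cL_i\otimes J^{-1})\\
m<0&\bigoplus H^0(\cL_i\otimes J^{-1})&H^1(J^2)
\end{array}
$$
In both cases the canonical bundle and the determinant of the obstruction
bundle restrict to $\cO(-4|m|)$ on a fiber. The terms of the Koszul complex
for $\Ovir\otimes\Kvir^{1/2}$ thus run from $\cO(-4|m|)$ to $\cO$. Only the
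two extreme terms have cohomology along the fibers. Each gives a line bundle
on $\Pic^mB$ whose square is $(\det\mathcal A\otimes\det\mathcal B)^{\pm1}$.

By Grothendieck-Riemann-Roch, $\det R\Gamma(\cL\otimes J^k)$ has degree $k^2a$
on $\Pic^mB$ for every $\cL\in\Pic^0B$, where $a$ depends only on the
Poincar\'e bundle. So $\det\mathcal A\otimes\det\mathcal B$ has degree
$\pm(2^2a-4a)=0$, and the index of the component is $0$. Since $\mathsf{M2}$
is a union of components of $\fH$, this proves Theorem~\ref{t3}. \qed

\appendix

\section{Appendix}

\subsection{Proof of the splitting lemma}

We will construct an operator $f$ which commutes with the connecting
homomorphism, is nilpotent on its source, and is injective on its target. The
question is \'etale local on $M$. We fix a closed point $x$ as in
\eqref{closed} and shrink the neighborhood of $p(x)$ whenever necessary.

\subsubsection{A local model}\label{a_model}

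Put $V=\bigoplus V_j$, $G=\prod GL(V_j)$, and $\fg=\operatorname{Lie}G$. Since
$I_C$ has projective dimension $\le1$, the tangent complex at $x$ has
cohomology $H^{-1}=\fg$, $H^0$, $H^1$, $H^2$, and no other. Up to a trivial
summand,
\begin{equation}\label{quiver}
H^0=\bigoplus_j\Big(\End V_j\otimes T_{x_j}X\ \oplus\
V_j\otimes\Hom(I_C,\cO_{x_j})\ \oplus\ V_j^\vee\otimes\Ext^2(\cO_{x_j},I_C)\Big).
\end{equation}
We view a point of $H^0$ as a collection of matrices, vectors, and covectors.

By \cite[Theorem 4.12]{AHR} and \cite{AHPS}, over an \'etale neighborhood of
$p(x)$ the stack $\fM$ is $[\Spec R/G]$, with $x$ a fixed point. Attaching
cells as in \cite[Theorem 4.1]{BBJ}, which can be done equivariantly because
$G$ is reductive, we may take
$$
R=\cO(U)\otimes\Lambda E_1\otimes\Sym E_2\,,\qquad E_i=(H^i)^\vee\,.
$$
Here $E_i$ is in degree $-i$, and $U$ is a smooth affine $G$-variety with
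$T_xU=H^0$. By Luna's theorem we may assume that $U$ is the pullback of $H^0$
along an \'etale map to $H^0/\!/G$. The differential is given by maps
$$
\sigma:E_1\to\cO(U)\,,\qquad \delta:E_2\to\cO(U)\otimes E_1\,,
$$
both vanishing at $x$. Let $U_0=\{\sigma=0\}$ be the classical truncation of
$\Spec R$. We may also assume $\bL_{\cL_1}$ is given by a character of $G$.

\subsubsection{}
Although $X$ is not Calabi-Yau, $\cK$ is trivial near the points $x_j$. This
is enough for the following

\begin{Lemma}\label{l_stab}
After a change of generators, $E_2=\fg$, and for every $y\in U_0$ the kernel
of $\delta_y$ is the Lie algebra $\fg_y$ of the stabilizer of $y$. At $x$, the
identification of $E_2=\Hom(I,I\otimes\cK)_0$ with $\fg$ is given by
trivializations of $\cK$ at the points $x_j$.
\end{Lemma}

\begin{proof}
The top cohomology sheaves of the tangent and cotangent complexes on $U_0$ are
\begin{align*}
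\Ext^3(I,I)_0&=\operatorname{Coker}\big(\cO\otimes E_1^\vee\to\cO\otimes E_2^\vee\big)\,,\\
\Ext^3(I,I\otimes\cK)_0&=\operatorname{Coker}\big(\Omega_U\to\cO\otimes\fg^\vee\big)\,.
\end{align*}
For a sufficiently ample line bundle $A$, choose smooth surfaces in $|A|$ and
$|A\otimes\cK|$ which avoid the points $x_j$ and contain no component of $C$.
Their equations give maps
$$
\RHom(I,I)_0\longleftarrow\RHom(I,I\otimes A^{-1})_0\longrightarrow
\RHom(I,I\otimes\cK)_0\,.
$$
At $x$, the restriction of $I$ to either surface is an ideal sheaf of points.
Its traceless $\Ext^0$ and $\Ext^2$ vanish, with any line bundle twist. So
near $x$ the cones of both maps live in degree $1$, and the two sheaves above
are equivariantly isomorphic.

Both presentations are minimal at $x$. As $G$ is reductive, the isomorphism
lifts to an equivariant map $\cO_U\otimes E_2^\vee\to\cO_U\otimes\fg^\vee$,
which is invertible near $x$. This is the required change of generators.
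\end{proof}

\subsubsection{The operator}

Up to a shift and a line bundle, $\hO$ is the dual of $R$ over $\cO_U$, that is,
\begin{equation}\label{koszul}
\big(\cO_U\otimes\Lambda E_1^\vee\otimes\C[\fg]\,,\ \
\sigma\wedge{}+\iota_{\delta(\phi)}\big)\,.
\end{equation}
Here $\phi\in\fg$, and linear functions of $\phi$ have degree $2$. The ring
$\C[\fg]$ acts on this complex by $\cO_U$-linear chain maps. The components of
$\sigma$ and of $\delta(\phi)$ act by null-homotopic maps. By
Lemma~\ref{l_stab}, the cohomology of \eqref{koszul} is a finitely generated
$\cO_U\otimes\C[\fg]$-module supported on
\begin{equation}\label{supp}
\{(y,\phi):\ y\in U_0,\ \phi\in\fg_y\}\,.
\end{equation}
We set
$$
f(\phi)=\tr_{\Lambda^kV}\Lambda^k\phi\ \in\ \C[\fg]^G\,.
$$
This acts on the whole long exact sequence of local cohomology.

\subsubsection{The strata}

For a point of \eqref{quiver}, let $\ell^+$ be the codimension of the subspace
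generated by the vectors under the matrices. Let $\ell^-$ be the dimension of
the largest subspace which is preserved by the matrices and killed by the
covectors. We claim that on $U_0$ these are the functions $\ell^\pm$ of
Section~\ref{s_wall}.

For a decomposition $V=V'\oplus V''$ compatible with the $V_j$, let $\lambda$
be the cocharacter that scales $V''$. The numbers just defined are the largest
values of $\dim V''$ for which $\lambda(t)y$ has a limit, at one end of
$\C^\times$ or at the other.

A cocharacter with a limit is the same as a map
$[\C/\C^\times]\to\fM$, that is, a filtration of $I$ with associated graded in
$\fM$. Indeed, our chart is pulled back from $M$, so every such map lifts to
it. The graded pieces of nonzero weight have the form $Q_w[-1]$, with $Q_w$ of
finite length. On the chart, $R\Gamma(I)$ has class $-V$ plus a trivial
representation, so these lengths are the multiplicities of the weights in $V$.
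Thus the limits of $\lambda$ correspond to triangles in which a sheaf of
length $\dim V''$ is a quotient or a subobject. The largest possible lengths
are $\ell^+(I)$ and $\ell^-(I)$, as claimed.

\subsubsection{Nilpotence}

An element $\phi\in\fg_y$ commutes with the matrices and annihilates the
vectors and the covectors. Therefore $\rk\phi\le\ell^\pm(y)$ for both signs.
So $f$ vanishes on the part of \eqref{supp} that lies over $\{\ell^\pm<k\}$. A
power of $f$ then kills the cohomology sheaves of \eqref{koszul} on this open
set, and a higher power kills its hypercohomology. Thus $f$ is nilpotent on
the source of the connecting homomorphism.

\subsubsection{Reduction to the fixed locus}\label{a_fixed}

Fix the sign. From \eqref{quiver}, the locus $\{\ell^\pm=k\}\subset U$ is a
disjoint union of smooth subvarieties $S=G\times_PY$. Here $\dim V''=k$, $P$
is the parabolic subgroup defined by $\lambda$, and $Y$ is the attracting set
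of an open subset $Y^0\subset U^\lambda$. Let $L$ be the Levi subgroup of $P$
and let $\fu$ be the nilpotent radical of its Lie algebra. Orient $\lambda$ so
that the normal bundle $N_S$ has weight $+1$, and put
$$
W=\hO|_{Y^0}\otimes\det N_S\,,
$$
where we restrict the complex of vector bundles \eqref{koszul}.

As in \cite{Te}, filter the $G$-invariant local cohomology along $S$ by the
order of the pole and by weights. Up to shifts, the quotients are
\begin{equation}\label{gr}
R\Gamma\big(Y^0,\ W\otimes\Sym^aN_S\otimes\Sym^bN^\vee_{Y^0/Y}\otimes
\Lambda^c\fu^\vee\big)^L\,.
\end{equation}
The last three factors have total weight $a+b+c$. Each term of $W$ has finite
rank, so the filtration is finite in each cohomological degree. It is
preserved by $f$.

All weights of $\lambda$ in $E_1$ and $\fg$ lie in $\{0,\pm1\}$. Grouping the
generators of \eqref{koszul} by weight, we find that $W$ is the tensor product
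of a line bundle and three complexes $W^0$, $W^{1}$, $W^{-1}$. The complex
$W^0$ is dual to the algebra
$$
R^\lambda=\cO(U^\lambda)\otimes\Lambda E_1^\lambda\otimes\Sym\fl\,,
\qquad\fl=\operatorname{Lie}L\,,
$$
and it is acyclic away from $U_0$. The complex $W^1$ has weights $\ge0$.

Along $Y^0\cap U_0$, the weight $-1$ part of the tangent complex is the
complex $T^\pm$ of \eqref{TN}:
$$
T^\pm=\big[\,\fu\to N_{Y^0/Y}\to(E_1^\vee)_{-1}\to(\fg^\vee)_{-1}\,\big]\,.
$$
By condition (2), its last map is onto near $Y^0\cap U_0$. There $W^{-1}$ is
quasi-isomorphic to the exterior algebra of the kernel of this map, and its
lowest weight is that of the determinant of the kernel. Including the line
bundle factor, the lowest possible weight in the cohomology of $W$ is that of
$\bL_{\cL_1}\otimes(\det T^\pm)^{-1}=\cD^\pm$. By \eqref{wt}, this weight is $0$.

Hence \eqref{gr} is acyclic unless $a=b=c=0$. The part of the target of the
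connecting homomorphism that comes from $S$ is therefore
$$
\mathsf H=H^*(Y^0,W)^L\,,
$$
up to a shift, and compatibly with $f$.

A coordinate on $\fg$ of negative weight kills $\mathsf H$, because
$H^*(Y^0,W)$ has no negative weights. Every monomial of $f$ that does not lie
in $\C[\fl]$ contains such a coordinate. So $f$ acts on $\mathsf H$ through
its restriction to $\fl$.

\subsubsection{Translations}

The summand of nonzero weight in the universal complex gives a map
$\Spec R^\lambda\to\fC_k$. Choose an \'etale map from a neighborhood of the
points $x_j$ to $\C^3$ which separates these points. It induces an \'etale map
from an open substack of $\fC_k$ to the corresponding stack for $\C^3$. The
latter is the quotient by $GL(k)$ of the derived scheme with matrix
coordinates $A_i$, $B_i$, $D$ of degrees $0$, $-1$, $-2$, and differential
$$
dB_1=[A_2,A_3]\ \ \textup{and cyclically}\,,\qquad dD=\sum_i[A_i,B_i]\,.
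$$
The function $\tr D$ is closed. Its linear part at a sheaf $Q$ is the identity
times the coordinate 3-form, as an element of
$\Ext^3(Q,Q)^\vee=\Hom(Q,Q\otimes\cK)$.

Pulling back $\tr D$, we get an $L$-invariant cocycle $\zeta\in R^\lambda$ of
degree $-2$, defined near $x$. Let $\zeta_1:U^\lambda\to\fl$ be its component
in $\cO(U^\lambda)\otimes\fl$. By Lemma~\ref{l_stab}, $\zeta_1(x)$ is zero on
$V'$ and invertible on $V''$. Thus
$$
f(\zeta_1(x))\ne0\,.
$$
The map $U^\lambda/\!/L\to U/\!/G$ is finite, and $x$ is the only point above
$p(x)$. After shrinking, we may therefore assume that $\zeta$ is defined and
$f(\zeta_1)$ is invertible on all of $U^\lambda$.

Multiplication by $\zeta$ on $W^0$ gives an operator $\partial$ of degree $-2$
on $\mathsf H$. For an invariant function $g$ on $U^\lambda\times\fl$, the
commutator $[\partial,g]$ is the derivative of $g$ along $\fl$ in the
direction $\zeta_1$.

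\subsubsection{Conclusion of the proof}

Suppose $f$ is not injective on $\mathsf H$. Since $\mathsf H$ is bounded
below, we can choose $h\ne0$ of smallest degree such that $f^mh=0$ for some
$m$. Then $f^{m+1}\partial h=0$, so $\partial h=0$ by minimality. As $f^m$ is
homogeneous of degree $km$ on $\fl$,
$$
0=\partial^{km}(f^mh)=(km)!\,f(\zeta_1)^m\,h\,.
$$
This contradicts the invertibility of $f(\zeta_1)$.

So $f$ is injective on the target of the connecting homomorphism and nilpotent
on its source. Lemma~\ref{l_split} follows. \qed

\end{document}
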